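\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,esint,geometry,hyperref}
\newcommand\B{\mathbb{B}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\epsilon}
\newcommand\one{\mathbf{1}}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Non-minimizing Bernoulli problems]{Lipschitz regularity for non-minimizing Bernoulli problems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that stationary points of Bernoulli-type energies which satisfy $u_k\Delta u_l=0$ weakly are locally Lipschitz. This holds in every dimension, for vector-valued maps and for any bounded phase function, with no assumption of continuity or sign. It extends a planar theorem of De Philippis, Hirsch and Nahon, and includes the two-phase problem. We also show that in dimension at least three stationarity alone does not imply Lipschitz regularity, even for non-negative functions, as conjectured by Kriventsov and Weiss.
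\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\B_1$ be the unit ball of $\R^d$. For a $p\times d$ matrix $A$ set $S(A)=|A|^2I-2A^TA$. A map $u\in H^1(\B_1,\R^p)$ which is critical under inner variations for the energy $\int|\nabla u|^2+\chi$, where the \emph{phase} $\chi$ is a function of $u$, satisfies
\begin{equation}\label{inner}
\int\big(S(\nabla u)+\chi I\big):D\xi=0\qquad\text{for all }\xi\in C_c^\infty(\B_1,\R^d).
\end{equation}
The choice $\chi=\one_{u\ne0}$ defines the \emph{stationary solutions of the Bernoulli problem}. The choice $p=1$, $\chi=\lambda^+\one_{u>0}+\lambda^-\one_{u<0}$ gives the two-phase problem. Harmonicity away from the zero set is a separate condition. Its weak form is $u_k\Delta u_l=0$, that is,
\begin{equation}\label{outer}
\int\nabla(\eta u_k)\cdot\nabla u_l=0\qquad\text{for all }\eta\in C_c^\infty(\B_1),\ 1\le k,l\le p.
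\end{equation}

Minimizers of the one-phase and two-phase problems are Lipschitz by \cite{AC81,ACF84}. Kriventsov and Weiss \cite{KW25} built a theory of non-minimizing one-phase solutions in which a Lipschitz bound is part of the definition. They conjectured that \eqref{inner} has non-Lipschitz solutions \cite[Rem.~3.1]{KW25}. The closest earlier results are these.
\begin{itemize}
\item Let $d=2$ and $\chi=\one_{u\neq0}$. De Philippis, Hirsch and Nahon proved that \eqref{inner} and \eqref{outer} imply Lipschitz regularity \cite[Th.~8]{DHN26}, and that \eqref{inner} alone suffices if $p=1$ \cite[Cor.~7]{DHN26}.
\item Let $p=1$, and \emph{assume} that $u$ is H\"older continuous and harmonic in $\{u\ne0\}$. In any dimension, Restrepo \cite{R26} proved Lipschitz regularity when $u\ge0$ and $\one_{u>0}\le\chi\le1$. For signed $u$ and bounded $\chi$ he obtained the modulus of continuity $r\sqrt{\log(1/r)}$. He left open the two-phase Lipschitz bound, the necessity of the H\"older assumption, and the regularity under \eqref{inner} alone for $d\ge3$.
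\item If $\chi$ is constant, the two-valued map $\{u,-u\}$ is stationary for the Dirichlet energy. H\"older continuity of stationary multi-valued maps in higher dimensions is obtained in the recent preprint \cite{Q26}.
\end{itemize}

\subsection{Main results}

\subsubsection{Lipschitz regularity}

\begin{theorem}\label{main}
Let $d,p\ge1$. Let $u\in H^1(\B_1,\R^p)$ and $\chi\in L^\infty(\B_1)$ satisfy \eqref{inner} and \eqref{outer}. Then
\[
\|\nabla u\|_{L^\infty(\B_{1/2})}\le C(d,p)\Big(\|u\|_{L^2(\B_1)}+\|\chi\|_{L^\infty(\B_1)}^{1/2}\Big).
\]
\end{theorem}

No relation between $u$ and $\chi$ is required beyond \eqref{inner}, and $u=|x_1|$ shows that the regularity is optimal. With $\chi=\one_{u\ne0}$, this is \cite[Th.~8]{DHN26} in every dimension. The theorem removes both the H\"older assumption and the logarithm from \cite{R26}, and covers the two-phase problem for all $\lambda^\pm$. It also shows that the Lipschitz assumption of \cite{KW25} can locally be replaced by $u\in H^1$.

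\subsubsection{Failure under stationarity alone}

The other planar result, \cite[Cor.~7]{DHN26}, is false in every higher dimension.

\begin{theorem}\label{counter}
Let $d\ge3$ and $\gamma\in(\frac12,1)$. There is a continuous $u\in H^1(\B_1,\R)$ which satisfies \eqref{inner} with $\chi=\one_{u\ne0}$ and
\[
2(x_1^+)^\gamma\le u\le3(x_1^+)^\gamma .
\]
\end{theorem}

So the conjecture of \cite{KW25} is true for \eqref{inner} alone when $d\ge3$. By Theorem~\ref{main} it is false for $H^1$ functions that satisfy the other conditions of their definition.

\subsection{Idea of the proof}

Theorem~\ref{main} is proved in two steps.
\begin{itemize}
\item[--] We first show that a solution close to a non-zero constant cannot vanish. Otherwise, at some scale, its energy would concentrate along a plane of codimension two, around which $u$ has a logarithmic profile. This profile pushes outwards. The concentrated part of $S(\nabla u)$ is almost non-negative and cannot balance it.
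\item[--] Next we consider a zero at which the slope is large. If the Weiss energy there is below the value of the surrounding phase, we find a nearby zero where the deficit is larger by a fixed factor. The slope changes only by the square root of the deficit. The process could then go on forever, which is absurd. Hence there is no deficit, and this keeps the slope from growing at small scales.
\end{itemize}

Several ideas are borrowed. Lemma~\ref{positive} is a quantitative statement in the spirit of the vanishing mass theorem of Gennaioli and Rindler \cite{GR26}, from which we take the use of the heat flow. The selection of a plane and the study of the region around it are inspired by Naber and Valtorta \cite{NV17,NV24}. The field $M$ in Proposition~\ref{drop} imitates the interaction Morawetz functional of \cite{CKSTT}. Lemma~\ref{nonneg} combines the classical dimension reduction with the adjusted frequency of \cite{R26}. Lemma~\ref{translate} is an analogue of the frequency pinching of \cite{DMSV}. Theorem~\ref{counter} uses convex integration, as in \cite{N54,MS03}. We do not use \cite{Q26}, but in view of it we claim no novelty for H\"older continuity when $\chi$ is constant.

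\subsection{Notation and organization of the paper}

Section~\ref{s2} proves H\"older continuity, Section~\ref{s3} proves Theorem~\ref{main}, and Section~\ref{s4} proves Theorem~\ref{counter}.

Adding dummy variables, and a constant to $\chi$, we assume $d\ge3$ and $\chi\ge0$. A \emph{solution} in an open set is a pair $(u,\chi)\in H^1_\loc\times L^\infty$ with $\chi\ge0$ satisfying \eqref{inner} and \eqref{outer} there. If $(u,\chi)$ is a solution, so is $(\lambda u(x+r\,\cdot),\lambda^2r^2\chi(x+r\,\cdot))$. Constants, including those implicit in $\lesssim$ and $\approx$, depend only on $d,p$. We write $\B_{x,r}=x+r\B_1$ and
\begin{gather*}
e=|\nabla u|^2,\qquad T_{ij}=\partial_iu\cdot\partial_ju,\qquad S=S(\nabla u)=eI-2T,\\
\Theta(x,r)=r^{2-d}\int_{\B_{x,r}}(e+\chi),\qquad h(x,r)=\fint_{\B_{x,r}}|u|^2 .
\end{gather*}
The standard mollifier is $\varphi=c\exp(-1/(1-|x|^2))\one_{\B_1}$, and $\varphi_r=r^{-d}\varphi(\cdot/r)$.

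\section{H\"older regularity of solutions}\label{s2}

\subsection{Preliminary estimates}

\begin{lemma}\label{basic}
A solution has the following properties, on balls contained in its domain.
\begin{enumerate}
\item[(i)] $\Delta|u|^2=2e$. Hence $\sup_{\B_{x,r/2}}|u|^2\lesssim h(x,r)$ and
\[
r^{2-d}\int_{\B_{x,r/2}}e\lesssim h(x,r)-h(x,r/2)\lesssim\Theta(x,r).
\]
\item[(ii)] For $s<r$, $\ \Theta(y,r)-\Theta(y,s)\ge2\int_{\B_{y,r}\setminus\B_{y,s}}|x-y|^{-d}|(x-y)\cdot\nabla u|^2dx$.
\item[(iii)] $\int\nabla(\eta F(u))\cdot\nabla u_l=0$ for $\eta\in C_c^\infty$ and smooth $F$ with $F(0)=0$. On any open set where $|u|$ has a positive lower bound, $u$ is harmonic and $\chi$ is locally constant.
\item[(iv)] $\Delta u$ is a measure, and $|\fint_{\B_2}u|\,|\Delta u|(\B_1)\lesssim\int_{\B_2}e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) is the trace of \eqref{outer}, together with $r\partial_rh=cr^{-d}\int_{\B_{x,r}}(r^2-|y-x|^2)e\,dy$. (ii) is the usual monotonicity formula, obtained from \eqref{inner} with radial fields; the extra term $2r^{1-d}\int_{\B_{y,r}}\chi$ in $\partial_r\Theta$ is non-negative.

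As $u$ is locally bounded, \eqref{outer} extends to compactly supported $\eta\in H^1\cap L^\infty$. Writing $F(u)=\sum u_kF_k(u)$ gives the identity in (iii). Taking $F=1$ outside a small ball gives harmonicity. Then $\dv S=0$, so $\nabla\chi=0$.

For (iv), rotate the target so that all components of $\fint_{\B_2}u$ are equal, and let $w=u_l$. In (iii) let $F(u)$ be a non-decreasing function of $\pm w$ approximating $\one_{\pm w>0}$. This gives $\Delta w^\pm\ge0$, so $|\Delta w|\le\Delta|w|$. By \eqref{outer}, $\int\nabla(\eta|w|)\cdot\nabla|w|=0$. With $t=\fint_{\B_2}|w|$ and a cutoff $\eta$, Poincar\'e's inequality gives
\[
t\int\eta\,d\Delta|w|=\int\nabla\big(\eta(|w|-t)\big)\cdot\nabla|w|\lesssim\int_{\B_2}e.\qedhere
\]
\end{proof}

The next lemma says that the small scales of $u$ contribute an almost non-negative stress.

\begin{lemma}\label{positive}
Let $E>0$ be small. Let $(u,\chi)$ be a solution in $\B_8$ with $|\fint_{\B_8}u|\ge\frac18$, $\int_{\B_8}e\le E$ and $\chi\le E^{3/2}$. For every field $\Xi\in C^1_c(\B_1)$ of non-negative symmetric matrices,
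\[
\int\big(S-S(\varphi*\nabla u)\big):\Xi\ge-CE^{9/8}\|\Xi\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Put $G=\varphi*\nabla u$ and $V=\nabla u-G$. For $r\le1$ we have $u-\varphi_r*u=K_r*\Delta u$, where $K_r$ vanishes outside $\B_r$ and $|\nabla K_r|\lesssim|x|^{1-d}$. By Lemma~\ref{basic}(iv) and (ii),
\[
\|\nabla u-\varphi_r*\nabla u\|_{L^1(\B_2)}\lesssim rE,\qquad\|\varphi_r*\nabla u\|_{L^\infty(\B_2)}\lesssim E^{1/2}/r .
\]
Choosing $r=\min(1,CE^{1/2}/\lambda)$ gives $|\B_2\cap\{|V|>\lambda\}|\lesssim E^{3/2}\lambda^{-2}$.

Take a cutoff $\eta\in C_c^\infty(\B_2,[0,1])$ equal to $1$ on $\B_1$. Set $\eps=E^{1/2}$ and
\begin{gather*}
\Sigma=E^{-1}\eta S(V),\qquad F=E^{-1}\eta\big(S+\chi I-S(V)-S(G)\big),\\
\varrho=|\Sigma|+|F|+|\dv(\Sigma+F)|+\eta .
\end{gather*}
By \eqref{inner} and the bound $|G|+|\nabla G|\lesssim E^{1/2}$,
\begin{equation}\label{weak}
\|\varrho\|_{L^1}\lesssim1,\qquad\|F\|_{L^1}\lesssim\eps,\qquad|\{|\Sigma|>\lambda\}|\lesssim\eps/\lambda .
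\end{equation}
Let $P_t$ be the heat semigroup. Put $\varrho_t=P_t\varrho$, $l=\log\varrho_t$, and consider the bounded function $X=(A,B,b)=P_t(\Sigma,F,|F|)/\varrho_t$. The operator $\mathcal L=\Delta+2\nabla l\cdot\nabla-\partial_t$ satisfies
\[
\mathcal LX=0,\qquad\mathcal Ll=|\nabla l|^2,\qquad\frac d{dt}\int\varrho_tf=-\int\varrho_t\mathcal Lf,
\]
where Gaussian decay justifies the last identity for the functions $f$ below. The choice $f=|X|^2$ gives $\int_0^1\!\int\varrho_t|\nabla X|^2\lesssim1$.

Let $\Phi(X)$ be the squared distance of $A+bI$ from the cone of non-negative matrices. It is convex and $C^{1,1}$, with $|D\Phi|\lesssim\Phi^{1/2}$. The matrix $A$ has the form $(\tr N)I-2N$ with $N\ge0$, so any two of its eigenvalues have a non-negative sum. Thus, where $\Phi>0$, one eigenvalue is $-(b+\Phi^{1/2})$ and the others are at least $b+\Phi^{1/2}$. Since $|B|\le b$,
\[
\Phi^{1/2}|\nabla l|\le|(A+B)\nabla l|=\big|\varrho_t^{-1}P_t\dv(\Sigma+F)-\dv(A+B)\big|\lesssim1+|\nabla X| .
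\]
Let $\psi:\R\to[0,1]$ equal $1$ below $\eps^{-1/2}$ and $0$ above $2\eps^{-1/2}$, with $|\psi'|+|\psi''|\lesssim\eps^{1/2}$. For $f=\psi(l)\Phi(X)$, convexity gives
\[
\mathcal Lf\ge2\psi'\nabla l\cdot\nabla(\Phi(X))+(\psi'+\psi'')\Phi|\nabla l|^2\ge-C\eps^{1/2}(1+|\nabla X|^2).
\]
Since $\Phi\le|A|^2\le|A|$, \eqref{weak} yields
\[
\limsup_{t\to0}\int\varrho_tf\le\int_{\{|\Sigma|\le\exp(2\eps^{-1/2})\}}|\Sigma|\lesssim\eps\big(\eps^{-1/2}+\log(1/\eps)\big)\lesssim\eps^{1/2}.
\]
At time $t=\eps$ we have $\varrho_t\lesssim\eps^{-d/2}$, so $\psi(l)=1$, and we obtain $\int\varrho_\eps\Phi\lesssim\eps^{1/2}$. Now $P_\eps\Sigma\ge-\varrho_\eps(b+\Phi^{1/2})I$, and the right-hand side has $L^1$ norm $\lesssim\eps^{1/4}$. As $|P_\eps\Xi-\Xi|\lesssim\eps^{1/2}\|\Xi\|_{C^1}$, we conclude that $\int\Sigma:\Xi\ge-C\eps^{1/4}\|\Xi\|_{C^1}$.
\end{proof}

\subsection{A lower bound on the drop of the energy density}

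Fix $R=100$.

\begin{proposition}\label{drop}
Let $\delta>0$ be small and $\ell=\log(1/\delta)$. Let $(u,\chi)$ be a solution in $\B_{2R}$ with
\[
\delta\le\Theta(0,1)\le\Theta(0,2R)\le4\delta,\qquad\chi\le\delta^4,\qquad\tfrac13\le\Big|\fint_{\B_{2R}}u\Big|\le3 .
\]
Then $\int_{\B_R}e(y)\big(\Theta(y,R)-\Theta(y,\delta)\big)dy\ge\delta^3\ell^3$.
\end{proposition}

\begin{proof}
Suppose not. Put $\sigma=\delta^2\ell^3$ and $\rho=\ell^{-4d}$, and write $O_*(t)$ for a quantity bounded by $C\ell^Ct$. By Lemma~\ref{basic}(ii), $\Theta(y,r)\lesssim\delta$ for $y\in\B_R$ and $r\le R$, and
\begin{equation}\label{radial}
\int_{\B_R}e(y)\int_{\B_{y,r}}|(x-y)\cdot\nabla u(x)|^2dx\,dy\lesssim r^d\delta\sigma+\delta^4\qquad(\delta\le r\le R).
\end{equation}

\emph{Step 1: the energy lies near a plane.}
We have $\int_{\B_1}e\ge\delta/2$. By \eqref{radial}, the points $y\in\B_1$ with $\int_{\B_{y,R}}|(x-y)\cdot\nabla u|^2\le C\sigma$ carry energy at least $\delta/4$. The $t$-neighbourhood of an affine space of dimension at most $d-3$ carries energy $\lesssim t\delta$ in $\B_1$. So we can choose $d-1$ such points, each at distance $\gtrsim1$ from the affine span of the previous ones.

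Use the first point as the new origin. Choose coordinates $x=(x',x'')\in\R^2\times\R^{d-2}$ so that the points span $L=\{x'=0\}$. Taking differences gives
\[
\int_{\B_{50}}|\nabla''u|^2+|x'\cdot\nabla u|^2\lesssim\sigma .
\]
Indices $a,b$ will refer to $x'$, and $j$ to $x''$. Repeated indices are summed. Note that
\[
S_{aa}=2|\nabla''u|^2,\qquad S_{ab}x_ax_b=|x'|^2e-2|x'\cdot\nabla u|^2,\qquad S_{aj}=-2\partial_au\cdot\partial_ju .
\]
Test \eqref{inner} with $\eta(x'')(400-|x'|^2)_+^2x'$, where $\eta$ is a cutoff between radii $10$ and $20$. We get
\begin{equation}\label{plane}
\int_{\B_{10}}|\nabla''u|^2+|x'|^2e\lesssim\sigma .
\end{equation}

Let $\kappa(x')$ be a radial cutoff between radii $1$ and $2$, and let $f\in C^1_c(\B_5)$. By \eqref{plane}, replacing $f$ by $\kappa(x')f(0,x'')$ changes $\int fe$ by $O_*(\delta^{3/2})\|f\|_{C^1}$. If $\int_Lf=0$, then $f(0,\cdot)=\dv\xi$ for a field $\xi$ on $L$ supported in $\{|x''|<6\}$, with $\|\xi\|_{C^1}\lesssim\|f\|_{C^1}$. Testing \eqref{inner} with $\kappa\xi$ gives $|\int\kappa e\dv\xi|\lesssim\sigma\|f\|_{C^1}$. Hence there is $m_0$ such that, for every $f\in C_c^1(\B_5)$,
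\begin{equation}\label{constant}
\int fe=m_0\int_Lf+O_*(\delta^{3/2})\|f\|_{C^1}.
\end{equation}
A fixed $f\ge\one_{\B_2}$ shows that $m_0\approx\delta$.

\emph{Step 2: the logarithmic profile.}
By \eqref{plane} and Cauchy--Schwarz with the weight $|x'|^2+\delta$, we have $\|\nabla u\|_{L^1(\B_{10})}\lesssim\delta\ell^2$. Let $\bar u=\fint_{\B_{10}}u$ and $\beta=\frac1{d+2}$. The Poincar\'e and Nash inequalities give $\frac14\le|\bar u|\le4$ and, on $\B_{10}$,
\[
\|u-\bar u\|_{L^2}\lesssim\|\nabla u\|_{L^1}^{2\beta}\|\nabla u\|_{L^2}^{1-2\beta}=O_*(\delta^{1/2+\beta}).
\]
So \eqref{outer} reads $\bar u_k\int f\,d\Delta u_l=\int f\nabla u_k\cdot\nabla u_l+O_*(\delta^{1+\beta})\|f\|_{C^1}$. The main term is symmetric in $k,l$ and has trace $\int fe$. Therefore
\[
|\bar u|^2\int f\,d\Delta u=\bar u\int fe+O_*(\delta^{1+\beta})\|f\|_{C^1}.
\]
Set $q=m_0\bar u/(2\pi|\bar u|^2)$, so that $|q|\approx\delta$, and $v=u-q\log|x'|$. By \eqref{constant}, $\int f\,d\Delta v=O_*(\delta^{1+\beta})\|f\|_{C^1}$. Also $\|\nabla v\|_{L^1(\B_5)}\lesssim\delta\ell^2$.

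Let $s=\rho/100$. The function $\varphi_s-\varphi$ is the Laplacian of a smooth function supported in $\overline\B_1$ whose $C^2$ norm is $O_*(1)$. Hence, in $\B_4$, $\varphi_s*\nabla v=\varphi*\nabla v+O_*(\delta^{1+\beta})=O(\delta\ell^2)$. It follows that $G=\varphi_s*\nabla u$ is $O_*(\delta)$ in $\B_4$, and
\begin{equation}\label{log}
G=q\otimes\frac{x'}{|x'|^2}+O(\delta\ell^2)\qquad\text{in }\B_4\cap\{|x'|>s\}.
\end{equation}

Let $\Xi\in C_c^1(\B_4)$ be non-negative and symmetric, with $\|\Xi\|_{C^1}=O_*(1)$. Split it by a partition of unity into $O_*(1)$ pieces supported in balls of radius $s$, and apply Lemma~\ref{positive} to each piece. The relevant means of $u$ are $\bar u+O_*(\delta)$. We can always take $E=C\delta$. By \eqref{plane} we can take $E=\delta^2\ell^C$ if the ball meets $\{|x'|\ge\rho/4\}$. Thus
\begin{align}
\int S:\Xi&\ge-O_*(\delta^{9/8}),\label{P1}\\
\int S:\Xi&\ge\int S(G):\Xi-O_*(\delta^{9/4})\quad\text{if }\Xi=0\text{ on }\{|x'|\le\rho/4\}.\label{P2}
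\end{align}

\emph{Step 3: a field with positive divergence.}
Let $\kappa_0(x')$ be a radial cutoff between radii $\rho/4$ and $\rho/2$. Choose $g$ so that $rg(r)$ is smooth and concave, equals $r$ for $r\le\rho$, and equals $2\rho$ for $r\ge3\rho$. The field $X=g(|x'|)x'$ satisfies $0\le DX\le gI$, and $g'\le0$, $g\le\min(1,2\rho/r)$. Let $\vartheta$ be the standard mollifier of radius $\rho$ on $\R^{d-2}$. For $w\in\R^{d-2}$ with $|w|<1$, put $\langle f\rangle(w)=\int f(x)\vartheta(w-x'')dx$, and
\begin{gather*}
m=\langle\kappa_0e\rangle,\qquad\Gamma_a=\langle\kappa_0x_ae\rangle,\qquad J_{aj}=\langle\kappa_0S_{aj}\rangle,\qquad P=2\langle\kappa_0|\nabla''u|^2\rangle,\\
Y_j=\langle\kappa X_aS_{aj}\rangle,\qquad M_j=mY_j-\Gamma_aJ_{aj}.
\end{gather*}
By \eqref{plane} and \eqref{constant}, $m\approx\delta$, while $\Gamma,J=O_*(\delta^{3/2})$ and $P,Y=O_*(\delta^2)$. For $f\in\{\kappa_0,\kappa_0x_a,\kappa X_a\}$ and $1\le i\le d$, \eqref{inner} gives
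\[
\partial_{w_j}\langle fS_{ij}\rangle=\langle S_{ib}\partial_bf\rangle+O_*(\delta^4).
\]
With \eqref{plane}, this shows that $\partial_jm$, $\partial_j\Gamma_a-J_{aj}$ and $\partial_jJ_{aj}$ are $O_*(\delta^2)$. Consequently $\dv M=m\dv Y-|J|^2+O_*(\delta^{7/2})$, that is,
\begin{equation}\label{divM}
\dv M=(mP-|J|^2)+m\langle(\kappa-\kappa_0)S:DX\rangle+m\langle S_{ab}X_a\partial_b\kappa\rangle+O_*(\delta^{7/2}).
\end{equation}

We estimate the three terms in turn. Let $\lambda$ be the largest eigenvalue of the non-negative matrix $\langle\kappa_0T\rangle$. By \eqref{P1}, $2\lambda\le m+O_*(\delta^{9/8})$. Hence
\[
|J|^2=4\sum_{a,j}\langle\kappa_0T_{aj}\rangle^2\le2\lambda P\le mP+o(\delta^3).
\]
For the second term use \eqref{P2} and \eqref{log}:
\[
\langle(\kappa-\kappa_0)S:DX\rangle\ge2\pi|q|^2\int_\rho^1(-g')dr-C\delta^2\ell^4\rho\log(1/\rho)-O_*(\delta^{9/4})\gtrsim\delta^2 .
\]
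The third term has $L^1(dw)$ norm $\lesssim\delta\rho\sigma=o(\delta^3)$. Testing \eqref{divM} with a fixed non-negative bump function, we obtain
\begin{equation}\label{lower}
\int_{|w|<1}|M|\gtrsim\delta^3 .
\end{equation}

\emph{Step 4: the field is too small.}
Write $\kappa X-\kappa_0y'=\kappa g\,(x'-y')+(\kappa g-\kappa_0)y'$, with $\kappa,\kappa_0,g,X$ evaluated at $x'$. Expand the products in $M$ as double integrals. The last summand contributes $\Gamma_a\langle(\kappa g-\kappa_0)S_{aj}\rangle=O_*(\delta^{7/2})$. So
\[
\int_{|w|<1}|M|\le2\int Q\,|\nabla''u(x)|\,d\nu+O_*(\delta^{7/2}),
\]
where $Q=g(|x'|)\,|(x'-y')\cdot\nabla u(x)|$ and
\[
d\nu=\kappa(x')\kappa_0(y')e(y)\Big(\int_{|w|<1}\vartheta(w-x'')\vartheta(w-y'')dw\Big)dx\,dy .
\]
Since $m\approx\delta$, \eqref{plane} gives $\int(|\nabla''u|^2+|x'|^2e)(x)\,d\nu\lesssim\delta\sigma$. Let $\rho_1=\rho^{1-1/d}$. Where $|x'|>\rho_1$, we have $Q^2\lesssim\rho^{2/d}|x'|^2e(x)$. Where $|x'|\le\rho_1$, we have
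\[
|x-y|\le4\rho_1,\qquad Q\le|(x-y)\cdot\nabla u|+2\rho|\nabla''u|,\qquad d\nu\lesssim\rho^{2-d}e(y)\,dx\,dy .
\]
By \eqref{radial}, $\int Q^2d\nu\lesssim(\rho^{2/d}+\rho^{2-d}\rho_1^d)\delta\sigma\lesssim\rho^{2/d}\delta\sigma$. Cauchy--Schwarz now gives $\int|M|\lesssim\rho^{1/d}\delta\sigma=\delta^3/\ell$, which contradicts \eqref{lower}.
\end{proof}

\subsection{Solutions close to a constant}

Summing Proposition~\ref{drop} over all scales shows that little energy lies where $u$ is small.

\begin{lemma}\label{little}
Let $\eps$ be small. If a solution in $\B_1$ has $|\fint_{\B_1}u|=1$ and $\int_{\B_1}e+\|\chi\|_{L^\infty}\le\eps$, then
\[
\int_{\B_{1/2}\cap\{|u|\le1/2\}}e\lesssim\frac1{\log(1/\eps)}\int_{\B_1}e .
\]
\end{lemma}

\begin{proof}
Let $r_k=\frac14(2R)^{-k}$. For $x\in\B_{1/2}$, the sequences $\Theta_k=\Theta(x,r_k)\lesssim\eps$ and $h_k=h(x,r_k)$ are non-increasing. Moreover $h_0=1+O(\eps^{1/2})$, $h_k-h_{k+1}\lesssim\Theta_k$, and $h_k\to|u(x)|^2$ for a.e.\ $x$. Call $k\ge1$ \emph{good} for $x$ if
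\[
h_{k-1}\ge\tfrac12,\qquad\Theta_{k-1}\le2\Theta_k,\qquad r_k^2\eps\le(\Theta_k/2)^4 .
\]
The sum of $\Theta_k$ over the indices violating the second or third condition is $\lesssim\eps^{1/4}$. Hence $\sum_{k\text{ good}}\Theta_k\gtrsim1$ at a.e.\ $x$ with $|u(x)|\le\frac12$.

Let $\delta=2^{-j}$, and let $A_{k,j}$ be the set of $x$ for which $k$ is good and $\delta\le\Theta_k<2\delta$. It is empty unless $j\gtrsim\log(1/\eps)$. For $x\in A_{k,j}$, Proposition~\ref{drop} applies to $u(x+r_k\,\cdot)$ and gives
\[
\delta\int_{\B_{x,r_k}}e\lesssim\frac1{\delta j^3}\int_{\B_{x,Rr_k}}e(y)\big(\Theta(y,Rr_k)-\Theta(y,\delta r_k)\big)dy .
\]
Here $\Theta(y,Rr_k)\le2^d\delta$, so we may replace $\Theta$ by $\min(\Theta,2^d\delta)$. Sum over a maximal $r_k$-separated subset of $A_{k,j}$, and then over $k$. The balls have bounded overlap for each $k$, and each radius lies in $\lesssim j$ of the intervals $[\delta r_k,Rr_k]$. By monotonicity of $\Theta$,
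\[
\sum_k2^{-j}\int_{A_{k,j}}e\lesssim j^{-2}\int_{\B_1}e .
\]
Summing over $j\gtrsim\log(1/\eps)$ finishes the proof.
\end{proof}

\begin{proposition}\label{epsreg}
There is $\eps_0>0$ such that every solution in $\B_1$ with $\int_{\B_1}e+\|\chi\|_{L^\infty}<\eps_0h(0,1)$ is harmonic and nowhere zero in $\B_{1/2}$.
\end{proposition}

\begin{proof}
We claim that, for a small $\theta=\theta(d)$ and then a small $\eps$, the hypotheses of Lemma~\ref{little} imply
\begin{equation}\label{decay}
\theta^{2-d}\int_{\B_\theta}e\le\frac14\int_{\B_1}e .
\end{equation}
Take counterexamples with $\eps\to0$, with means $\bar u$ and energies $E=\int_{\B_1}e$. Along a subsequence, $(u-\bar u)/\sqrt E$ converges weakly in $H^1$ to some $v$. By Lemma~\ref{basic}(iv), $v$ is harmonic in $\B_{1/2}$. Let $F$ be smooth, with $F(0)=0$ and $F(z)=1$ for $|z|\ge\frac12$. For $\eta\in C_c^\infty(\B_{1/2})$, use Lemma~\ref{basic}(iii) with $\eta(u-F(u)\bar u)$, and then Lemma~\ref{little}:
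\[
\Big|\int\eta e+(u-\bar u)\cdot(\nabla\eta\cdot\nabla u)\Big|\le C_\eta\int_{\B_{1/2}\cap\{|u|\le1/2\}}\big(e+|u-\bar u||\nabla u|\big)=o(E).
\]
Thus $E^{-1}\int\eta e\to-\int v\cdot(\nabla\eta\cdot\nabla v)=\int\eta|\nabla v|^2$, so the convergence is strong in $H^1_\loc(\B_{1/2})$. As $\theta^{2-d}\int_{\B_\theta}|\nabla v|^2\le C\theta^2<\frac14$, this proves \eqref{decay}.

By Poincar\'e's inequality we may normalize $|\fint_{\B_1}u|=1$ in the proposition. Iterate \eqref{decay} on the balls $\B_{x,\theta^i/2}$, for $x\in\B_{1/2}$. The scaled energies are $\lesssim4^{-i}\eps_0$, and successive means differ by $\lesssim2^{-i}\eps_0^{1/2}$. So the means keep norm at least $\frac12$, and the iteration never stops. Hence $|u|\ge\frac12$ a.e.\ in $\B_{1/2}$, and Lemma~\ref{basic}(iii) applies.
\end{proof}

\begin{corollary}\label{holder}
Every solution is continuous, and harmonic in $\{u\ne0\}$. For some $\alpha\in(0,1)$, solutions in $\B_1$ satisfy
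\[
\|u\|_{C^\alpha(\B_{1/2})}\lesssim\|u\|_{L^2(\B_1)}+\|\chi\|_{L^\infty}^{1/2}.
\]
If solutions $(u_n,\chi_n)$ have $u_n$ bounded in $L^2_\loc$ and $\|\chi_n\|_{L^\infty}\to0$, then a subsequence converges locally uniformly and in $H^1_\loc$ to a solution with zero phase.
\end{corollary}

\begin{proof}
Normalize the right-hand side to $1$. Let $Z$ be the complement of the largest open set where $u$ is harmonic and nowhere zero. The hypothesis of Proposition~\ref{epsreg} fails on every ball centred at $x\in Z$. By Lemma~\ref{basic}(i), $h(x,r)\lesssim h(x,2r)-h(x,r)+r^2$. Iterating, we get $\sup_{\B_{x,r}}|u|\lesssim r^\alpha$ for $x\in Z\cap\B_{3/4}$ and $r\le\frac18$. With interior estimates outside $Z$, this gives the H\"older bound and $Z=\{u=0\}$.

A locally uniform and weak $H^1_\loc$ limit $u$ of solutions is harmonic in $\{u\ne0\}$. Testing with $\eta(u_k^\pm-t)^+$ and letting $t\downarrow0$ gives \eqref{outer}. Then $\int\eta|\nabla u_n|^2=\frac12\int|u_n|^2\Delta\eta\to\int\eta|\nabla u|^2$. So the convergence is strong, and \eqref{inner} passes to the limit.
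\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s3}

\subsection{The Weiss energy}

We use a smoothed version of the energy of \cite{W98}. Let $Z=\{u=0\}$ and $\varphi_{y,r}=\varphi_r(\cdot-y)$. Define $\tilde\varphi_{y,r}$ by $\nabla\varphi_{y,r}=-\tilde\varphi_{y,r}\,(x-y)$; it is smooth, and positive on $\B_{y,r}$. Set
\begin{gather*}
H(y,r)=\int\tilde\varphi_{y,r}|u|^2,\qquad W(y,r)=\int\varphi_{y,r}(e+\chi)-H(y,r),\\
\Lambda=\sqrt H,\qquad\zeta_y=(x-y)\cdot\nabla u-u .
\end{gather*}
The quantities $H$ and $W$ are invariant under the rescaling $u\mapsto r^{-1}u(y+r\,\cdot)$. We think of $\Lambda$ as the slope of $u$.

Split $x=(x',x'')\in\R^k\times\R^{d-k}$ with $k\ge1$, and put $\zeta'=x'\cdot\nabla u-u$. For smooth $f$ radial in $x'$, define $\dot f$ by $\nabla'f=\dot fx'$. If $\psi\in C_c^\infty$ is radial in $x'$ and $f=\dv(\psi x')$, then
\begin{equation}\label{cylinder}
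\int f(e+\chi)+\dot f|u|^2=2\int\dot\psi|\zeta'|^2+\zeta'\cdot(\nabla''\psi\cdot\nabla''u)-\psi|\nabla''u|^2 .
\end{equation}
Indeed, \eqref{inner} with $\xi=\psi x'$ and \eqref{outer} with $\eta=\psi$ give
\[
\int f(e+\chi)+2\psi|\nabla''u|^2=2\int\zeta'\cdot(\nabla\psi\cdot\nabla u).
\]
It remains to use $\nabla'\psi\cdot\nabla'u=\dot\psi(\zeta'+u)$ and $2\int\dot\psi\,\zeta'\cdot u=-\int\dot f|u|^2$.

At $(y,r)$ we also have
\begin{gather}
r\partial_rH=2\int\tilde\varphi_{y,r}\,u\cdot\zeta_y=2W-2\int\varphi_{y,r}\chi,\label{dH}\\
r\partial_rW=2\int\tilde\varphi_{y,r}|\zeta_y|^2,\qquad\partial_{y_i}W=2\int\tilde\varphi_{y,r}\,\zeta_y\cdot\partial_iu .\label{dW}
\end{gather}
These follow respectively from \eqref{outer}, from \eqref{cylinder} with $k=d$ and $\psi=\varphi_{y,r}$, and from \eqref{inner} with $\xi=\varphi_{y,r}\mathbf e_i$. By Cauchy--Schwarz, for $z\in\R^d$,
\begin{equation}\label{dL}
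|r\partial_r\Lambda|^2\le\int\tilde\varphi_{y,r}|\zeta_y|^2=\tfrac12r\partial_rW,\qquad|z\cdot\nabla_y\Lambda|^2\le\int\tilde\varphi_{y,r}|z\cdot\nabla u|^2 .
\end{equation}

\begin{lemma}\label{nonneg}
$W(x,r)\ge0$ for every $x\in Z$.
\end{lemma}

\begin{proof}
Put $W_0=W-\int\varphi_{x,r}\chi\le W$. By \eqref{dH}, \eqref{dW} and Cauchy--Schwarz,
\begin{equation}\label{freq}
r\partial_r(W/H)\ge2H^{-2}W_0(W_0-W).
\end{equation}
First let $\chi=0$. Then $N=1+W/H$ is non-decreasing, and $r\partial_r\log H=2(N-1)$. Let $\gamma$ be the infimum of $N(0,r)$ over all solutions with zero phase, $u(0)=0$ and $H(0,r)>0$. H\"older continuity gives $\gamma\ge\alpha$. Take solutions $u_n$ in this class with $N(0,n)\to\gamma$ and $H(0,1)=1$. By Corollary~\ref{holder}, a subsequence converges to an entire solution $v\not\equiv0$ with $v(0)=0$ and $N(0,\cdot)\equiv\gamma$. Equality in Cauchy--Schwarz gives $x\cdot\nabla v=\gamma v$.

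If $v(y)=0$, then for large $r$ we have $\gamma\le N(y,r)\le\lim_{t\to\infty}N(y/t,1)=\gamma$. So $(x-y)\cdot\nabla v=\gamma v$ as well, and $y\cdot\nabla v=0$. Thus $\{v=0\}$ is a subspace along which $v$ is invariant. If it is a hyperplane, $v$ is linear on each side. Otherwise it is removable, and $v$ is a harmonic polynomial. In both cases $\gamma\ge1$.

For general $\chi$, suppose that $W(x,r_0)<0$. Then $W<0$ on $(0,r_0]$, and \eqref{freq} gives $W/H\le-t$ there, for some $t>0$. By \eqref{dH}, $H(x,r)$ increases to $\infty$ as $r\downarrow0$. The maps $u(x+r\,\cdot)/(r\Lambda(x,r))$ then subconverge to a solution with zero phase which vanishes at $0$ and has $H(0,1)=1$, $N(0,1)\le1-t$. This contradicts $\gamma\ge1$.
\end{proof}

\begin{lemma}\label{translate}
For a solution in $\B_8$ and $|y|\le\frac14$,
\begin{gather*}
\int_{\B_2}|\zeta_0|^2\lesssim W(0,8)-W(0,1),\\
c\int_{\B_{1/2}}|y\cdot\nabla u|^2\le W(0,1)-W(y,1)+C\big(W(0,8)-W(0,1)\big).
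\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{dW}. Let $I_m=\int_0^1t^m\tilde\varphi_{ty,1}dt$. Since $\zeta_{ty}=\zeta_0-ty\cdot\nabla u$, \eqref{dW} gives
\[
W(y,1)-W(0,1)=2\int I_0\,\zeta_0\cdot(y\cdot\nabla u)-I_1|y\cdot\nabla u|^2 .
\]
A function $0\le g\le K$ on $[0,1]$ satisfies $(\int g)^2\le2K\int tg$, so $I_0^2\lesssim I_1$. The right-hand side is therefore at most $C\int_{\B_2}|\zeta_0|^2-\int I_1|y\cdot\nabla u|^2$. Finally, $I_1\gtrsim1$ on $\B_{1/2}$.
\end{proof}

\subsection{Zeros with a large slope}

From now on, $(u,\chi)$ is a solution in $\B_1$ with $\|u\|_{L^2(\B_1)}\le1$ and $0\le\chi\le1$. By scaling, it suffices to bound $\nabla u$ in this case. We have $0\le W\lesssim1$ for centres in $Z\cap\B_{9/10}$ and radii at most $\frac1{20}$.

A \emph{pair} is any $(x,r)$ with $x\in Z\cap\B_{7/8}$ and $r\le10^{-4}$. For a pair, for $y\in Z\cap\B_{x,4r}$ and for $r/8\le s\le16r$, the last two lemmas and \eqref{dL} give
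\begin{equation}\label{compare}
\begin{gathered}
\fint_{\B_{x,8r}}|(y-x)\cdot\nabla u|^2\lesssim r^2,\qquad|\Lambda(y,s)-\Lambda(x,r)|\lesssim1,\\
\Lambda(x,r)^2\le1+\int\varphi_{x,r}e .
\end{gathered}
\end{equation}
Fix $\tau=\tau(d)\le\frac1{100d}$ so small that any subset of $\B_1\cap\{|x_1|\le\tau\}$ is covered by at most $\frac12\tau^{-d}$ balls of radius $\tau$ centred in that subset. Call a pair \emph{large} if $\Lambda(x,r)\ge M_0$, where $M_0=M_0(d,p)$ is big enough for the next two lemmas.

\begin{lemma}\label{flat}
If $(x,r)$ is large, then $Z\cap\B_{x,4r}$ lies in a slab of half-width $\tau r$ around a hyperplane through $x$. On the rest of $\B_{x,4r}$, the phase takes a single value $\bar\chi(x,r)$.
\end{lemma}

\begin{proof}
Rescale to $(x,r)=(0,1)$ and write $\Lambda=\Lambda(0,1)$. If there is no such slab, we find $d$ zeros in $\B_4$, each at distance at least $\tau$ from the span of the previous ones. Then \eqref{compare} gives $\int_{\B_1}e\lesssim1$ and $\Lambda\lesssim1$, which is excluded. So we may assume that the slab is $\{|x_1|\le\tau\}$.

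The phase is constant on each side of the slab. Suppose the two values differ. Then the sides lie in distinct components $\Omega_1,\Omega_2$ of $\{u\ne0\}$. Hence there are zeros $\mathbf e_j+t_j\mathbf e_1$ with $|t_j|\le\tau$, for $2\le j\le d$. They span a hyperplane $L$ whose unit normal $n$ has $n_1\ge0.99$, and $\int_{\B_4}|\nabla_Lu|^2\lesssim1$ by \eqref{compare}. Test \eqref{inner} with $\xi=n\int_0^2\varphi(\cdot\mp tn)dt$. This gives
\[
\Big|\int\big(\varphi(\cdot\mp2n)-\varphi\big)e\Big|\lesssim1+\int_{\B_3}|\nabla u||\nabla_Lu|\lesssim\Lambda,
\]
where we used Lemma~\ref{basic}(i) and \eqref{compare}. Therefore $\int_{\B_3\cap\Omega_i}e\gtrsim\Lambda^2$ for $i=1,2$.

Return to the original scale. We use the Alt--Caffarelli--Friedman estimate \cite{ACF84}, \cite[Ch.~12]{CS05}: if $v_1,v_2\ge0$ are continuous and subharmonic in $\B_{x,1/8}$, vanish at $x$ and satisfy $v_1v_2=0$, then
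\[
\prod_{i=1,2}\fint_{\B_{x,s}}|\nabla v_i|^2\lesssim\prod_{i=1,2}\int_{\B_{x,1/8}}v_i^2\qquad(s\le\tfrac1{16}).
\]
Apply it to $|u_k|\one_{\Omega_1}$ and $|u_l|\one_{\Omega_2}$ with $s=3r$, and sum over $k,l$. We get $\Lambda^4\lesssim1$, which is again excluded.
\end{proof}

Let $(x,r)$ and $(y,s)$ be large, with $|y-x|\le2r$ and $r/8\le s\le r$. Their two slabs do not cover $\B_{y,s}$, so
\begin{equation}\label{same}
\bar\chi(y,s)=\bar\chi(x,r).
\end{equation}
Define
\[
\mathcal D(x,r)=W(x,8r)-\min\{W(y,r):y\in Z,\ |y-x|\le r/4\}\ge0 .
\]

\begin{lemma}\label{loj}
If $(x,r)$ is large, $y\in Z$ and $|y-x|\le r/4$, then
\[
\bar\chi(x,r)-W(x,8r)\lesssim\mathcal D(x,r),\qquad|\Lambda(y,r/8)-\Lambda(x,r)|\lesssim\mathcal D(x,r)^{1/2}.
\]
\end{lemma}

\begin{proof}
Rescale to $(x,r)=(0,1)$. By Lemma~\ref{translate},
\[
\int_{\B_2}|\zeta_0|^2+\int_{\B_{1/2}}|y\cdot\nabla u|^2\lesssim\mathcal D\qquad(y\in Z,\ |y|\le\tfrac14).
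\]
The second claim follows from \eqref{dL}, by first shrinking the radius and then moving the centre.

Choose zeros in $\B_{1/4}$, each at distance more than $\frac1{100}$ from the span of the previous ones, for as long as possible. Write their span as $\{x'=0\}$, with $x'\in\R^k$. Then
\[
Z\cap\B_{1/4}\subset\{|x'|\le\tfrac1{100}\},\qquad\int_{\B_{1/2}}|\nabla''u|^2+|\zeta'|^2\lesssim\mathcal D .
\]
If $k=0$, then \eqref{compare} gives $\Lambda(0,1)\lesssim1$. So $k\ge1$. Each component of $\B_{1/4}\cap\{|x'|>\frac1{100}\}$ leaves the slab of Lemma~\ref{flat}, so $\chi=\bar\chi$ on this set.

Let $\beta\ge0$ be smooth and radial on $\R^k$, with integral $1$ and support in $\{\frac1{20}\le|x'|\le\frac1{10}\}$. Put
\[
f_1=\beta(x')\int_{\R^k}\varphi_{1/10}(z,x'')dz,\qquad f=\varphi_{1/10}-f_1 .
\]
Since $\int f\,dx'=0$ for each $x''$, the function $\psi=\int_0^1t^{k-1}f(tx',x'')dt$ belongs to $C_c^\infty(\B_{1/4})$. It satisfies $\dv(\psi x')=f$. By \eqref{cylinder},
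\[
W(0,\tfrac1{10})=\bar\chi+\int\big(f_1e+\dot f_1|u|^2\big)+O(\mathcal D).
\]
In polar coordinates $x'=\varrho\theta$, an integration by parts in $\varrho$ turns the last integral into
\[
\int f_1\Big(|\nabla''u|^2+\varrho^{-2}\big(|\zeta'|^2+|\nabla_\theta u|^2-(k-1)|u|^2\big)\Big).
\]
If $k=1$, this is non-negative. Let $k\ge2$. Near the support of $f_1$, the maps $u$, $\zeta_0$ and $\nabla''u$ are harmonic, and $\zeta'=\zeta_0-x''\cdot\nabla''u$. Interior estimates give, on this support,
\[
(\Delta_\theta+k-1)u=-\varrho\partial_\varrho\zeta'-(k-1)\zeta'-\varrho^2\Delta''u=O(\mathcal D^{1/2}).
\]
The eigenvalues of $\Delta_\theta+k-1$ on $\mathbb S^{k-1}$ are integers. Hence
\[
\Big|\int_{\mathbb S^{k-1}}|\nabla_\theta u|^2-(k-1)|u|^2\Big|\le\int_{\mathbb S^{k-1}}|(\Delta_\theta+k-1)u|^2\lesssim\mathcal D .
\]
In all cases, $W(0,8)\ge W(0,\frac1{10})\ge\bar\chi-C\mathcal D$.
\end{proof}

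Iterating this lemma rules out any deficit.

\begin{lemma}\label{nodeficit}
There is $M_1\ge M_0$ such that $W(x,r)\ge\bar\chi(x,r)$ for every pair with $x\in\B_{4/5}$ and $\Lambda(x,r)\ge M_1$.
\end{lemma}

\begin{proof}
Let $x_0=x$ and $r_j=8^{-j-1}r$. Let $x_{j+1}$ attain the minimum in $\mathcal D_j=\mathcal D(x_j,r_j)$. All the $x_j$ lie in $\B_{7/8}$. Put $w_j=\bar\chi(x,r)-W(x_j,8r_j)$. Then $w_{j+1}=w_j+\mathcal D_j$, and $w_j\le1$ by Lemma~\ref{nonneg}.

Suppose that $w_0>0$. By \eqref{compare}, $(x_0,r_0)$ is large if $M_1$ is big. Assume that $(x_j,r_j)$ is large for $j\le n$. By \eqref{same} and Lemma~\ref{loj}, $w_{j+1}\ge(1+c)w_j$ for $j\le n$. Therefore
\[
\sum_{j\le n}\mathcal D_j^{1/2}\le\sum_{j\le n}w_{j+1}^{1/2}\lesssim1,\qquad\Lambda(x_{n+1},r_{n+1})\ge M_1-C,
\]
with $C$ independent of $n$. If $M_1\ge M_0+C$, all these pairs are large by induction. Then $w_j\to\infty$, a contradiction.
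\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We claim that $\Lambda(x,r_1)\lesssim1$ for all $x\in Z\cap\B_{3/4}$ and $r_1\le10^{-4}$. Let $M\ge2M_1$ be a big constant, so that in particular $\Lambda(x,10^{-4})<M$. If $\Lambda(x,r_1)>M$, let $r_0>r_1$ be the first radius with $\Lambda(x,r_0)=M$. By \eqref{same}, $\bar\chi=\bar\chi(x,r)$ is constant for $r\in[r_1,r_0]$. By Lemma~\ref{nodeficit} and monotonicity, $\omega(r)=W(x,r)-\bar\chi$ is non-negative for $r\ge r_1$. We first show that
\begin{equation}\label{holes}
\int\varphi_{x,r}|\chi-\bar\chi|\le\omega(64r)\qquad(r_1\le r\le r_0).
\end{equation}

Let $y\in Z\cap\B_{x,2r}$. Lemma~\ref{translate} at scale $8r$ gives $W(y,r)\le W(y,8r)\le\bar\chi+C\omega(64r)$. By \eqref{compare}, $\Lambda(y,r)\ge\frac34M$. As long as $\Lambda(y,\cdot)\ge M/2$ on $[s,r]$, Lemma~\ref{nodeficit} and \eqref{same} give $W(y,s)\ge\bar\chi$. So \eqref{dL} yields
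\[
|\Lambda(y,s)-\Lambda(y,r)|^2\lesssim\omega(64r)\log(r/s).
\]
By continuity, $(y,s)$ is large, with $\bar\chi(y,s)=\bar\chi$, for all $s\in(s_0,r]$. Here $s_0=r\exp(-cM^2/\omega(64r))$, and $s_0=0$ if $\omega(64r)=0$.

Suppose that $z\in\B_{x,r}$ is at distance $s>s_0$ from $Z$, and let $y$ be a nearest zero. The phase is constant on $\B_{z,s}$, and this ball leaves the slab of $(y,s)$. So $\chi=\bar\chi$ on it. Thus $\B_{x,r}\cap\{\chi\ne\bar\chi\}$ lies within distance $s_0$ of $Z\cap\B_{x,2r}$. By Lemma~\ref{flat} and the choice of $\tau$, the latter set is covered by $C2^{-i}\tau^{-id}$ balls of radius $\tau^ir$ whenever $\tau^ir\ge s_0$. Hence
\[
\int\varphi_{x,r}|\chi-\bar\chi|\lesssim(s_0/r)^c\lesssim M^{-2}\omega(64r).
\]
This proves \eqref{holes} if $M$ is big enough.

By \eqref{dH} and \eqref{holes},
\[
H(x,r_1)-H(x,r_0)\le2\int_{r_1}^{r_0}\big(\omega(64r)-\omega(r)\big)\frac{dr}r\le2\int_{r_0}^{64r_0}\omega(r)\frac{dr}r\lesssim1,
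\]
and the claim follows.

Now let $z\in\B_{1/2}\setminus Z$ be at distance $s$ from $Z$. If $s\ge10^{-5}$, harmonicity gives $|\nabla u(z)|\lesssim1$. Otherwise it gives $|\nabla u(z)|\lesssim\Lambda(x,4s)\lesssim1$, where $x$ is a nearest zero. Finally, $\nabla u=0$ a.e.\ on $Z$.
\end{proof}

\section{Non-Lipschitz stationary solutions}\label{s4}

In this section $p=1$, $d\ge3$ and $D=\B_1\cap\{x_1>0\}$. For $z\in\R^d$ and a symmetric matrix $E$, put
\[
\mathcal Q(z)=2z\otimes z-\frac{|z|^2}{d-1}I,\qquad\widehat E=(\tr E)I-E .
\]
Then $S(z)=\widehat{\mathcal Q(z)}$ and $\tr\mathcal Q(z)=\frac{d-2}{d-1}|z|^2$. Also $\dv\widehat{D^2\psi}=0$ for every smooth $\psi$.

A \emph{subsolution} is a continuous $u\in H^1(\B_1)$ together with a symmetric field $E\in L^1(\B_1)$, with the following properties. Both vanish outside $D$. On an open subset of $D$ of full measure, both are smooth and $E$ is positive definite. Finally,
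\begin{equation}\label{sub}
\dv\big(S(\nabla u)+\one_DI+\widehat E\big)=0\quad\text{in }\B_1 .
\end{equation}

\begin{lemma}\label{step}
There is $c=c(d)\in(0,1)$ such that, for every subsolution $(u,E)$ and every $\eps>0$, some subsolution $(u+w,E')$ satisfies
\[
0\le w\le\eps x_1^+,\qquad\int|\nabla w|^2\lesssim\int\tr E,\qquad\int\tr E'\le(1-c)\int\tr E .
\]
\end{lemma}

\begin{proof}
At a point of the smooth set, let $v$ be a top unit eigenvector of $E$, and let $b$ be half the top eigenvalue. Near that point, $E>b\,v\otimes v$ and $\tr E\le4db$. By Vitali's theorem, we find finitely many disjoint closed balls $U$ in the smooth set, with unit vectors $v_U$ and numbers $b_U>0$, such that
\[
E>b_U\,v_U\otimes v_U\ \text{ on }U,\qquad\sum_Ub_U|U|\approx\int\tr E .
\]
We work in one ball and drop the index. Let $\theta=\theta(d)$ be small, and let $a$ be large compared with $\sqrt b$ and $\sup_U|\nabla u|$.

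Take a smooth $1$-periodic $g$ with $g''\ge-b$ everywhere and $g''\ge2a^2$ on an interval of length $b/(8a^2)$. Let $\eta$ be a cutoff supported in the interior of $U$ and equal to $1$ on the concentric ball of half the radius. Put $\psi=\lambda^{-2}\eta\,g(\lambda x\cdot v)$. Then $D^2\psi-\eta g''(\lambda x\cdot v)\,v\otimes v\to0$ uniformly as $\lambda\to\infty$. For large $\lambda$ we therefore have
\[
E+D^2\psi>0\ \text{ on }U,\qquad E+D^2\psi>2a^2v\otimes v\ \text{ on }O,
\]
where $O\subset U$ is open and $|O|\approx b|U|/a^2$.

Write $x^\perp=x-(x\cdot v)v$. Let $w$ be a finite sum of functions
\[
a\big(r_i-|(x-y_i)\cdot v|-\theta|(x-y_i)^\perp|\big)^+
\]
whose supports are disjoint, lie in $O$ and fill at least half of it. Taking the $r_i$ small ensures $w\le\eps x_1^+$. Almost everywhere on $\{w>0\}$ we have $\nabla w=\pm av+O(\theta a)$. There, by the choice of $\theta$ and $a$,
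\begin{gather*}
\mathcal Q(\nabla u+\nabla w)-\mathcal Q(\nabla u)\le2a^2v\otimes v-\Big(\frac{a^2}{d-1}-C\theta a^2-Ca|\nabla u|\Big)I\le2a^2v\otimes v,\\
|\nabla u+\nabla w|^2-|\nabla u|^2\ge a^2/2 .
\end{gather*}
Set $E'=E+D^2\psi+\mathcal Q(\nabla u)-\mathcal Q(\nabla u+\nabla w)$. Then $(u+w,E')$ satisfies \eqref{sub}. Off a closed null subset of $U$, it is smooth and $E'>0$. Moreover,
\[
\int_U|\nabla w|^2\lesssim b|U|,\qquad\int_U\tr(E-E')=\frac{d-2}{d-1}\int_U\big(|\nabla u+\nabla w|^2-|\nabla u|^2\big)\gtrsim b|U| .
\]
Doing this in every ball proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $u_0=2(x_1^+)^\gamma$. Since $\frac12<\gamma<1$, we have $u_0\in H^1(\B_1)$ and $|\nabla u_0|>1$ in $D$. Put $E_0=\frac{|\nabla u_0|^2-1}{d-1}\one_DI$. Then
\[
S(\nabla u_0)+\one_DI+\widehat{E_0}=2|\nabla u_0|^2(I-\mathbf e_1\otimes\mathbf e_1).
\]
This field depends only on $x_1$ and has zero first column, so it is divergence free. Thus $(u_0,E_0)$ is a subsolution.

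Apply Lemma~\ref{step} repeatedly, with $\eps=2^{-n}$ at step $n\ge1$. The fields $E_n$ tend to $0$ geometrically in $L^1$. The functions $u_n$ converge uniformly and in $H^1$ to some $u$ with $u_0\le u\le u_0+x_1^+\le3(x_1^+)^\gamma$. In particular $\{u\ne0\}=D$. Passing to the limit in \eqref{sub} gives \eqref{inner} with $\chi=\one_{u\ne0}$.
\end{proof}

\end{document}
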